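\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Rad}{\mathbf R}
\newcommand{\eps}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\ud}{\,\mathrm d}

\begin{document}

\title[Soliton resolution for general targets]{Soliton resolution for equivariant wave maps\\ into arbitrary compact targets}
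\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite energy wave maps from $\R^{1+2}$ to a compact Riemannian manifold which are equivariant under an isometric circle action. With no further hypothesis on the target or on the action, we show that such a map approaches, continuously in time, the set of sums of a radiation term and of harmonic spheres at separated scales. For the two-sphere, this extends the theorem of Jendrej and Lawrie from the scalar ansatz to the full equivariant class, in which the bubbles can rotate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting of the problem}
Let $\cN$ be a smooth compact Riemannian manifold without boundary on which the circle acts by isometries. By the equivariant embedding theorem \cite{MS}, we may assume that $\cN\subset\R^d$ and that the action is $x\mapsto e^{\theta A}x$, where $A$ is a skew-symmetric matrix with $e^{2\pi A}=\mathrm{Id}$. A wave map is a map $\Psi:\R^{1+2}\to\cN$ such that $\p_t^2\Psi-\Delta\Psi$ is normal to $\cN$. It is \emph{equivariant} if
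\[
\Psi(t,re^{i\theta})=e^{\theta A}u(t,r),\qquad u(t,r)\in\cN .
\]
With $\II$ the second fundamental form of $\cN$, the equation for $u$ is
\begin{equation}\label{eq:wm}
u_{tt}-u_{rr}-\frac{u_r}{r}-\frac{A^2u}{r^2}=\II_u(u_t,u_t)-\II_u(u_r,u_r)-\frac{\II_u(Au,Au)}{r^2}.
\end{equation}
We set
\[
\nabla u:=\Big(u_t,u_r,\frac{Au}{r}\Big),\qquad E(u(t);r_1,r_2):=\frac12\int_{r_1}^{r_2}|\nabla u(t,r)|^2\,r\ud r .
\]
The energy $E(u):=E(u(t);0,\infty)$ is the usual one divided by $2\pi$. The equation and the energy are unchanged by $u\mapsto u(\lam t,\lam r)$. We write $L^2$ for $L^2(r\ud r)$.

\begin{defn}
A \emph{finite energy solution} on a time interval $I$ is a continuous map $u:I\times(0,\infty)\to\cN$ such that $\nabla u\in C(I;L^2)$, equation \eqref{eq:wm} holds in the sense of distributions, and the energy is constant. A \emph{bubble} is a non-constant finite energy solution $\omega=\omega(r)$ independent of time. We write $\omega_\lam(r):=\omega(r/\lam)$.
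\end{defn}

This class contains the smooth equivariant wave maps of finite energy and their strong limits in the energy space.

The basic example is $\cN=\bS^2$, with $e^{\theta A}$ the rotation $\mathcal R_{k\theta}$ by the angle $k\theta$ about the vertical axis, $k\geq1$. If one requires in addition that $u$ stay on a fixed great circle, $u=(\sin\psi,0,\cos\psi)$, then \eqref{eq:wm} becomes the scalar equation
\begin{equation}\label{eq:scalar}
\psi_{tt}-\psi_{rr}-\frac{\psi_r}r+k^2\frac{\sin2\psi}{2r^2}=0,
\end{equation}
for which soliton resolution was proved by Jendrej and Lawrie \cite{JL}. In general, \eqref{eq:wm} is a system with derivatives in the nonlinearity. Its bubbles are not explicit and may form degenerate families, and the fixed points of the action need not be isolated.

\subsection{Statement of the results}

\begin{mainthm}[Soliton resolution]\label{thm:main}
Let $\cN$ and $A$ be as above, and let $u$ be a finite energy solution on $[0,T_+)$. There are a number $E_*\ge0$ and a radiation term $\Rad(t)\in L^2$ with the following property. Every sequence $t_n\to T_+$ has a subsequence for which there exist $M\geq0$, bubbles $\omega^1,\dots,\omega^M$ with $\sum_jE(\omega^j)=E_*$, and scales $\lam_{n,j}>0$, such that
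\begin{equation}\label{eq:main}
\Big\|\nabla u(t_n)-\Rad(t_n)-\sum_{j=1}^M\nabla\omega^j_{\lam_{n,j}}\Big\|_{L^2}+\sum_{j=1}^M\frac{\lam_{n,j}}{\lam_{n,j+1}}\longrightarrow0 .
\end{equation}

\emph{(Global solution)} If $T_+=\infty$, then $\lam_{n,M+1}:=t_n$ and $\Rad(t)=\Gamma(t)\nabla u_{\mathrm L}(t)$. Here $u_{\mathrm L}$ is the profile of an $\R^d$-valued equivariant free wave of finite energy, and $\Gamma(t)\in SO(d)$ is continuous. One can take $\Gamma\equiv\mathrm{Id}$ if the fixed points of the action are isolated, or if $\nabla u(0)$ vanishes for large $r$.

\emph{(Blow-up solution)} If $T_+<\infty$, then $\lam_{n,M+1}:=T_+-t_n$ and $\Rad=(u_1^*,\p_ru_0^*,Au_0^*/r)$ for fixed finite energy data $(u_0^*,u_1^*)$.
\end{mainthm}

Since the sequence $t_n$ is arbitrary, the infimum of the left side of \eqref{eq:main} over all bubbles and scales tends to zero as $t\to T_+$ through all real values. For the sphere, the parameters can be chosen continuously. For $\iota=\pm1$ put
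\[
Q^\iota(r):=\frac{\big(2r^k,\ 0,\ \iota(1-r^{2k})\big)}{1+r^{2k}} .
\]

\begin{mainthm}[The two-sphere]\label{thm:sphere}
Let $\cN=\bS^2$ and $e^{\theta A}=\mathcal R_{k\theta}$, $k\geq1$. Let $u$ and $\Rad$ be as in Theorem~\ref{thm:main}, with $\Gamma\equiv\mathrm{Id}$. There are an integer $M\ge0$, alternating signs $\iota_j$, and continuous functions $\lam_j(t)>0$, $\phi_j(t)\in\R$, such that
\[
\Big\|\nabla u(t)-\Rad(t)-\sum_{j=1}^M\mathcal R_{\phi_j(t)}(\nabla Q^{\iota_j}_{\lam})\big|_{\lam=\lam_j(t)}\Big\|_{L^2}+\sum_{j=1}^M\frac{\lam_j(t)}{\lam_{j+1}(t)}\to0\quad\text{as }t\to T_+ .
\]
Here $\lam_{M+1}(t):=t$ if $T_+=\infty$, and $\lam_{M+1}(t):=T_+-t$ otherwise.
\end{mainthm}

\begin{rem}
For solutions of \eqref{eq:scalar} the phases are constant multiples of $\pi$, and Theorem~\ref{thm:sphere} is the decomposition of \cite[Theorem 1]{JL} written in $\R^3$. Our proof uses neither that theorem nor the earlier sequential results. If $T_+<\infty$ and $M=0$, then $\nabla u(t)$ converges in $L^2$ as $t\to T_+$. So $M\ge1$ whenever energy concentrates, as it does at a finite maximal time of existence for \eqref{eq:scalar} \cite{STZ94}.
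\end{rem}

\begin{rem}
For general targets, the bubbles in Theorem~\ref{thm:main} must be allowed to depend on the sequence. Engelstein and Mendelson \cite{EM} constructed a solution of \eqref{eq:wm}, with $\cN$ a warped product of $\mathbb T^2$ and $\bS^2$, which produces a continuum of different bubbles along different sequences of times.
\end{rem}

\begin{rem}
The rotation $\Gamma(t)$ is parallel transport along one outgoing light ray. It accounts for a possible slow drift of $u$ along a manifold of fixed points. We do not know whether it can always be removed. The conjecture without any symmetry is not proved here: our transport estimates along light rays require equivariance.
\end{rem}

The proof also shows that collisions are never elastic, for any target. For \eqref{eq:scalar} this is contained in \cite{JL}, and for $k=1$ in \cite{DKMM}.

\begin{prop}\label{prop:inelastic}
Let $u$ be a finite energy solution on $\R$ whose radiation vanishes in both time directions. Then $u$ is independent of time.
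\end{prop}

\subsection{History of progress on the problem}\leavevmode

\textbf{The scalar equation.} Shatah and Tahvildar-Zadeh \cite{STZ92} showed that no energy remains in the self-similar region, and Struwe \cite{St} extracted a harmonic map at a singularity. The resolution along one sequence of times is due to C\^ote, Kenig, Lawrie and Schlag \cite{CKLS} under an energy restriction, and to C\^ote \cite{Co} and Jia and Kenig \cite{JK} without it. The resolution in continuous time was obtained by Duyckaerts, Kenig, Martel and Merle \cite{DKMM} for $k=1$, and by Jendrej and Lawrie \cite{JL} for all $k$. Solutions with arbitrarily many bubbles have since been constructed by Krieger and Palacios \cite{KP} and by Hwang and Kim \cite{HK}.

\textbf{Systems.} When $A=0$ there are no bubbles. Regularity and scattering in this radial case are studied in \cite{CTZ,St2,Na,CKL}. Without symmetry, Sterbenz and Tataru \cite{ST} extract one bubble along a sequence of times for any compact target. For round spheres, Grinis \cite{Gri} obtained a full decomposition strictly inside the light cone along a sequence of times. Duyckaerts, Jia, Kenig and Merle \cite{DJKM} treated blow-up with energy just above that of one bubble. To our knowledge, Theorem~\ref{thm:sphere} is new for maps which leave a great circle, and for general targets Theorem~\ref{thm:main} is new even along a single sequence. Its formulation, with bubbles depending on the sequence, is modelled on the heat flow theorem of Jendrej, Lawrie and Schlag \cite{JLS}.

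\subsection{Summary of the proof: rigidity of limits and slow necks}
The argument of \cite{JL} rests on the coercivity of the energy near a multi-bubble and on an explicit formula for the force between neighbouring bubbles. Neither is available here, and we use no modulation analysis.

The first half of the proof shows that \emph{every} rescaled limit of $u$ is stationary. We follow the plan of Duyckaerts, Kenig and Merle \cite{DKM13,DKM23}, which reduces this to the rigidity of non-radiative solutions. The estimates along light rays of \cite{STZ92,CTZ} show that any limit $v$ satisfies $|\nabla v|\lesssim r^{-1}$. We improve this to $|\nabla v|\lesssim r^{-7/4}$ outside a light cone. For scalar equations, sharper results of this kind were proved by Collot, Duyckaerts, Kenig and Merle \cite{CDKM}. Then we apply the Morawetz identity of Grillakis \cite{Gril} and Sterbenz and Tataru \cite{ST} twice, with vertices at the distant times $\pm\tau$. In the sum, the momentum terms cancel. The remaining errors are $O(\tau^{-3/2})$, whereas the bulk term is approximately $\tau^{-1}\iint|v_t|^2$. Hence $v_t=0$.

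The second half shows that no energy remains in the necks between the bubbles. The main danger is a long geodesic in the fixed point set, held in tension by a small amount of kinetic energy near the origin. Geodesic necks do destroy the energy identity for $\alpha$-harmonic maps \cite{LW}. We solve the equation with $r$ as the evolution variable. This shows that, at a time when little radiation passes, $u_t$ is exponentially small in the logarithmic length of the neck, and stays so for a proportional distance beyond its inner end. The tension is therefore transmitted past the inner bubble, which contradicts an induction on the energy. Sard's theorem allows us to pass from these good times to all times.

\subsection{Notational conventions}
We treat both cases of Theorem~\ref{thm:main} together, as in \cite{JL}. In the global case we put $T_*:=\infty$. In the blow-up case we reverse and translate time, so that $u$ is defined on $(0,T_0]$, and put $T_*:=0$. Implicit constants may depend on $\cN$, $A$ and $E(u)$. We write $a_n\ll b_n$ if $a_n/b_n\to0$. The subscript ``loc'' in the variable $r$ refers to compact subsets of $(0,\infty)$. We use $\xi=t-r$, $\eta=t+r$ and $\p_\pm=\p_t\pm\p_r$. Lines $\xi=\mathrm{const}$ are \emph{outgoing rays}, and lines $\eta=\mathrm{const}$ are \emph{incoming rays}.

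\section{Preliminaries}

\subsection{Basic properties of finite energy solutions}\label{ssec:basic}
Let $Z(x):=Ax$ be the Killing field of the action and $\Fix$ its zero set. If $\Fix$ is empty there are no finite energy maps, so we assume it is not. Let $J$ be the covariant derivative of $Z$; thus $JX$ is the tangential part of $AX$. It is skew-symmetric. By Killing's identity, its covariant derivative is the curvature tensor contracted with $Z$, hence is $O(|Z|)$.

At $x\in\Fix$ we have $J=A|_{T_x\cN}$, with eigenvalues in $i\Z$. The action is linear in normal coordinates at $x$, so $|Z|\simeq\operatorname{dist}(\cdot,\Fix)$. Where $|Z|$ is small, let $P_k$, $k\in\Z$, be the spectral projection of $J$ on $T\cN\otimes\mathbb C$ for the eigenvalues near $ik$. These projections are smooth and orthogonal, and finitely many are nonzero. Their covariant derivatives vanish on $\Fix$, and $(J-ik)P_k$ vanishes there to second order.

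For a solution $u$, set $a:=\p_+u$, $b:=\p_-u$ and $z:=Au/r$. Equation \eqref{eq:wm} reads
\begin{equation}\label{eq:null}
\p_+b=\p_-a=\II_u(a,b)+\frac{a-b}{2r}+\frac{Jz}{r}.
\end{equation}
Let $\Pi(x)$ be the orthogonal projection onto $T_x\cN$, and $\Omega:=[\p_+\Pi(u),\Pi(u)]$. This is a skew-symmetric matrix of the form $\Omega_u(a)$, with $\Omega_x(\cdot)$ linear on $\R^d$ and smooth in $x$. Since $\Omega b=\II_u(a,b)$,
\begin{equation}\label{eq:transport}
\p_+(r^{1/2}b)=\Omega\,r^{1/2}b+r^{-1/2}\big(\tfrac12a+Jz\big).
\end{equation}
The right side of \eqref{eq:null} is locally integrable. We therefore take $b$ absolutely continuous on almost every outgoing ray, and $a$ on almost every incoming ray. The chain rule along these rays gives
\begin{equation}\label{eq:squares}
\p_+(r|b|^2)=a\cdot b+2Jz\cdot b,\qquad \p_-(r|a|^2)=-a\cdot b+2Jz\cdot a .
\end{equation}
Define
\[
F:=r^{1/2}(|a|^2+|z|^2)^{1/2},\qquad G:=r^{1/2}(|b|^2+|z|^2)^{1/2},
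\]
so that $F^2+G^2=2r|\nabla u|^2$. From \eqref{eq:squares} and $\p_\pm(r^{1/2}z)=r^{-1/2}(A\p_\pm u\mp z/2)$ we obtain
\begin{equation}\label{eq:FG}
|\p_+G|\lesssim F/r,\qquad|\p_-F|\lesssim G/r .
\end{equation}
In particular $F$ has a trace in $L^2_{\rm loc}$ on every outgoing ray, and $G$ on every incoming ray. Time reversal exchanges $F$ and $G$.

Put $e:=\frac12|\nabla u|^2$, $p:=u_t\cdot u_r$ and $q:=e-|z|^2$. Combining \eqref{eq:squares} with $\p_\pm|Au|^2=-2rJz\cdot\p_\pm u$ yields the conservation laws
\begin{equation}\label{eq:laws}
\p_t(re)=\p_r(rp),\qquad\p_t(r^2p)=\p_r(r^2q)-r|u_t|^2 .
\end{equation}
Both may be integrated against Lipschitz functions $\varphi(t,r)$ up to $r=0$, with no contribution from the axis. For the first law, this follows from the constancy of the energy if $\varphi$ is independent of $r$ near the axis, and in general by approximating with $\varphi(t,\max(r,\delta))$. For the second, a cut-off at $r\simeq\delta$ costs $O(E(u(t);\delta,2\delta))$, which tends to zero.

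The energy flux is $\frac12F^2\ud t$ across an outgoing ray and $\frac12G^2\ud t$ across an incoming ray. This gives finite speed of propagation, and
\begin{equation}\label{eq:flux}
\int_0^\sigma F(t+s,r+s)^2\ud s\le2E(u(t);r,r+2\sigma).
\end{equation}
By \eqref{eq:FG} and the Cauchy--Schwarz inequality, on almost every outgoing ray
\begin{equation}\label{eq:ray}
|G(t,r)-G(t+\sigma,r+\sigma)|\lesssim\int_0^\sigma\frac{F(t+s,r+s)}{r+s}\ud s\lesssim r^{-1/2}E(u(t);r,\infty)^{1/2}.
\end{equation}
The time-reversed statements also hold. Finally, for a stationary solution $r^2q$ is constant by \eqref{eq:laws}, so finite energy forces $q=0$.

\subsection{A linear estimate in the radial direction}
Let $B$ be a constant matrix. If $w_{tt}-w_{rr}-w_r/r-Bw/r^2=\mathfrak f/r^2$, then $\Phi=(\Phi_0,\Phi_1,\Phi_2):=(w,rw_t,rw_r)$ solves
\begin{equation}\label{eq:system}
r\p_r\Phi_0=\Phi_2,\qquad r\p_r\Phi_1=r\p_t\Phi_2+\Phi_1,\qquad r\p_r\Phi_2=r\p_t\Phi_1-B\Phi_0-\mathfrak f .
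\end{equation}
Let $I_r$ be time intervals such that $I_{r'}$ contains the $(r'-r)$-neighbourhood of $I_r$ for $r\le r'$. Let $\|\cdot\|_I$ be the supremum norm on $I$, or the supremum of the averages of the modulus over subintervals of a fixed length. Integrate $\Phi_0$ along $t=\mathrm{const}$ and $\Phi_1\pm\Phi_2$ along rays, and apply Gronwall's lemma. For any solution of \eqref{eq:system} and $r\le r'$ we get
\begin{equation}\label{eq:sideways}
\|\Phi(r)\|_{I_r}\lesssim\Big(\frac{r'}r\Big)^\nu\|\Phi(r')\|_{I_{r'}}+\int_r^{r'}\Big(\frac\rho r\Big)^\nu\|\mathfrak f(\rho)\|_{I_\rho}\frac{\ud\rho}\rho,
\end{equation}
where $\nu$ depends only on $|B|$. Only finitely many matrices $B$, determined by $A$, will occur. We fix an integer $\nu\geq1$ valid for all of them, and set $m:=\nu+1$.

\subsection{Extraction of the radiation}
The next lemma is a version of the argument of \cite{STZ92,CTZ}. In it, $F$ and $G$ are written as functions of $(\xi,\eta)$.

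\begin{lem}\label{lem:stz}
Let $0<\alpha<1$, $t>0$, $-t\le\xi_0<(1-\alpha)t$ and $H\ge3t$. If the solution is defined on the rectangle $[\xi_0,(1-\alpha)t]\times[t,H]$, then
\[
E(u(t);\alpha t,t-\xi_0)\lesssim_\alpha\int_t^HF(\xi_0,\eta)^2\ud\eta+\int_{\xi_0}^{(1-\alpha)t}G(\xi,H)^2\ud\xi .
\]
\end{lem}

\begin{proof}
Put $\xi_1:=(1-\alpha)t$ and $\varphi(\xi):=\|F(\xi,\cdot)\|_{L^2(t,H)}$. In the rectangle $r\ge\alpha\eta/2$. By \eqref{eq:FG}, $\sup_\eta G(\xi,\eta)\le G(\xi,H)+C_\alpha t^{-1/2}\varphi(\xi)$, and then
\[
\varphi(\xi)\le\varphi(\xi_0)+C_\alpha\int_{\xi_0}^\xi\big(t^{-1/2}G(\xi',H)+t^{-1}\varphi(\xi')\big)\ud\xi' .
\]
As $\xi_1-\xi_0\le2t$, Gronwall's lemma bounds $\varphi(\xi_1)^2$ by the right side of the claim. Finally, $E(u(t);\alpha t,t-\xi_0)$ is at most the sum of the fluxes across the sides $\xi=\xi_1$ and $\eta=H$.
\end{proof}

\begin{prop}\label{prop:rad}
For $0<\alpha<\beta<1$,
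\begin{equation}\label{eq:selfsim}
\lim_{t\to T_*}E(u(t);\alpha t,\beta t)=0 .
\end{equation}
There is $\Rad(t)$ of the form stated in Theorem~\ref{thm:main} such that $\|\mathbf 1_{r>t/2}\nabla u(t)-\Rad(t)\|_{L^2}\to0$. Consequently $E_*:=\lim_{t\to T_*}E(u(t);0,\alpha t)$ exists and does not depend on $\alpha\in(0,1)$.
\end{prop}

\begin{proof}
\textbf{Blow-up case.} Use Lemma~\ref{lem:stz} with $\xi_0=0$. The flux across this ray is finite, so the first term is small for small $H$. For fixed $H$ the second term tends to zero with $t$. Hence $E(u(t);\alpha t,t)\to0$.

By \eqref{eq:ray}, near any point $(0,r)$ with $r>0$, $G$ is bounded by an $L^2$ function of $\xi$, and $F$ by an $L^2$ function of $\eta$. So the right side of \eqref{eq:null} is square integrable there. Thus $u(t)$ converges locally uniformly as $t\to0$, and $\nabla u(t)$ converges in $L^2_{\rm loc}$ to some $\Rad=(u_1^*,\p_ru_0^*,Au_0^*/r)\in L^2$. Finite speed of propagation gives $E(u(t);t+\delta,\infty)\le\frac12\|\Rad\|_{L^2}^2$ for every $\delta>0$, hence for $\delta=0$. This upgrades the weak convergence of $\mathbf 1_{r>t}\nabla u(t)$ to strong convergence.

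\textbf{Global case.} By \eqref{eq:ray}, $G(\xi,\eta)=G_\infty(\xi)+O(r^{-1/2})$, and $G_\infty\in L^2(\R)$ by Fatou's lemma. Lemma~\ref{lem:stz} with $\xi_0=R$ and $H\to\infty$ gives
\[
\limsup_{t\to\infty}E(u(t);\alpha t,t-R)\lesssim_\alpha\int_R^\infty G_\infty^2\ud\xi .
\]
This proves \eqref{eq:selfsim}. Since $E(u(t);t+R,\infty)\le E(u(0);R,\infty)$, it remains to study a strip $|\xi|\le R$, for large $\eta$.

Fix $\xi_*<0$, take $R>|\xi_*|$, and let $\Gamma_0(\eta)\in SO(d)$ solve $2\Gamma_0'=\Omega(\xi_*,\eta)\Gamma_0$. By \eqref{eq:null},
\[
|\p_-\Omega|\lesssim FG/r+(F+G)r^{-3/2}.
\]
This is integrable on the strip, because $G\le G_\infty+1$ there and $\int(F/r)\ud\eta\lesssim1$. Hence $\int|\Omega(\xi,\eta)-\Omega(\xi_*,\eta)|\ud\eta$ is bounded for $|\xi|\le R$. By \eqref{eq:transport}, $\Gamma_0^{-1}r^{1/2}b$ has a limit $\gamma(\xi)$ as $\eta\to\infty$, for almost every $\xi$, and $|\gamma|\le G_\infty$.

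Put $\Gamma(t):=\Gamma_0(2t)$. The flux bound shows that $\Gamma_0(2t-\xi)-\Gamma(t)\to0$. Moreover $F(\xi,\eta)\le F(\xi_*,\eta)+C_R/\eta$, so $F\to0$ in $L^2(\mathrm dr)$ on the time slices of the strip. By dominated convergence, and letting $R\to\infty$,
\[
r^{1/2}\nabla u(t,r)-\tfrac12\Gamma(t)(\gamma,-\gamma,0)(t-r)\to0\quad\text{in }L^2((t/2,\infty);\mathrm dr).
\]
We now use the classical theory of radiation fields \cite{Fr}: for each $\tilde\gamma\in L^2(\R\times\bS^1)$ there is a finite energy free wave $W$ on $\R^{1+2}$ with $\nabla_{t,x}W-r^{-1/2}\tilde\gamma(t-r,\theta)(1,-x/r)\to0$ in $L^2(\R^2)$. Apply this to $\tilde\gamma=\frac12e^{\theta A}\gamma$, and average over the circle to make $W$ equivariant. Its profile is $u_{\mathrm L}$.

If $\nabla u(0)$ vanishes for large $r$, choose $\xi_*$ so negative that $a=0$ on this ray; then $\Gamma$ is constant. Suppose instead that $\Fix$ is finite. Along the ray, $a=\mathrm du/\mathrm dt$ and $\int(r|a|^2+|Z(u)|^2/r)\ud t<\infty$. So $|Z(u)|^2$ has an integrable derivative and tends to zero. Thus $u\to x\in\Fix$ and $\int|u-x||a|\ud t<\infty$. It follows that $(\mathrm{Id}-\Omega_x(u-x))\Gamma_0$ has an integrable derivative along the ray, so $\Gamma(t)$ converges. In both cases we absorb the limit into $\gamma$ before defining $u_{\mathrm L}$.
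\end{proof}

\subsection{Energies of multi-bubble configurations}
By Sacks and Uhlenbeck \cite{SU}, every bubble extends to a smooth harmonic map $\bS^2\to\cN$, and non-constant harmonic spheres have energy at least some $\eps_1>0$. Let $\Sigma\subset[0,\infty)$ be the set of finite sums of energies of harmonic spheres, in our normalization. It contains $0$.

\begin{lem}\label{lem:sard}
The set $\Sigma$ is closed and has empty interior.
\end{lem}

\begin{proof}
A bounded sum has a bounded number of nonzero terms. By the energy identity for harmonic maps \cite{Pa}, any finite limit of energies of harmonic spheres belongs to $\Sigma$. So $\Sigma$ is closed.

For the second claim we use the Lyapunov--Schmidt reduction, as in \cite{Si}. In a $C^{2,\alpha}$ chart centred at a harmonic sphere, the Euler--Lagrange operator is smooth, and its linearization is elliptic and self-adjoint. By the implicit function theorem, the nearby maps which this operator sends into the kernel of the linearization form a smooth finite-dimensional manifold. It contains all nearby harmonic maps. By separability, countably many such manifolds $X_i$ contain all harmonic spheres. Each element of $\Sigma$ is a critical value of the sum of the energies on one of the countably many products $X_{i_1}\times\dots\times X_{i_l}$. By Sard's theorem, $\Sigma$ has measure zero.
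\end{proof}

\section{Localized bubbling along every sequence}

Given $t_n\to T_*$ and $0<\lam_n\ll t_n$, we consider the solutions
\begin{equation}\label{eq:un}
u_n(t,r):=u(t_n+\lam_nt,\lam_nr),
\end{equation}
whose time intervals exhaust $\R$. This section is devoted to the following result.

\begin{lem}[Compactness lemma]\label{lem:compact}
Along a subsequence, $u_n\to\omega$ locally uniformly and $\nabla u_n\to\nabla\omega$ in $C_{\rm loc}(\R;L^2_{\rm loc})$, where $\omega$ is a bubble or a constant in $\Fix$.
\end{lem}

\subsection{Decay of non-radiative solutions}
We call $v:\R\times(0,\infty)\to\cN$ \emph{non-radiative} if it is locally Lipschitz, solves \eqref{eq:wm}, and both $r|\nabla v|$ and $E(v(t);0,\infty)$ are bounded. Its energy need not be constant, since energy may be exchanged with the axis. The statements of Section~\ref{ssec:basic} which do not involve the axis apply to $v$, and so does Lemma~\ref{lem:stz}. Since $F,G=O(r^{-1/2})$, letting $H\to\infty$ in that lemma gives
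\begin{equation}\label{eq:v-selfsim}
\lim_{t\to\pm\infty}E(v(t);\alpha|t|,|t|+R)=0\qquad(0<\alpha<1,\ R>0).
\end{equation}

\begin{lem}\label{lem:decay}
If $v$ is non-radiative, there are $R_0,C_v$ such that $|\nabla v|\le C_vr^{-7/4}$ for $r>|t|+R_0$.
\end{lem}

\begin{proof}
Let $\eps>0$ be small, depending on $\cN$ and $A$. After rescaling, $E(v(0);1,\infty)\le\eps^2$. Let $\cD:=\{r>|t|+1\}$. Letting $\sigma\to\infty$ in \eqref{eq:ray} and in its time reversal, we find $r|\nabla v|\lesssim\eps$ in $\cD$. Define
\[
N(r):=\operatorname*{ess\,sup}\big\{(r/r')^{1/4}\,r'|\nabla v(t,r')|:\ (t,r')\in\cD,\ r'\ge r\big\}.
\]
Then $N\lesssim\eps$, and $N(r')\le(r'/r)^{1/4}N(r)$ for $r'\ge r$. We write $f\in\cO(N^jr^{-l})$ if $|\p_{t,r}^\alpha f|\lesssim_\alpha N(r)^jr^{-l-|\alpha|}$ in $\cD$ for all multi-indices $\alpha$. Implicit constants in this proof do not depend on $\eps$ or $v$.

\textbf{Step 1.} (Regularity.) We claim that $\nabla v\in\cO(Nr^{-1})$. The bound of order zero holds by definition. Assume the bounds of order less than $j$. By \eqref{eq:null} and $z=Av/r$, we get those of order $j$, except for $\p_-^jb$ and $\p_+^ja$. In particular, with $h:=r^{-1/2}(a/2+Jz)$,
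\[
|\p_\xi^i\Omega|\lesssim r^{-1-i},\qquad|\p_\xi^ih|\lesssim Nr^{-3/2-i}\qquad(0\le i\le j).
\]
Since $r^{1/2}b\to0$ along outgoing rays, \eqref{eq:transport} gives
\[
r^{1/2}b(\xi,\eta)=-\frac12\int_\eta^\infty U(\xi;\eta,\eta')h(\xi,\eta')\ud\eta',
\]
where $U$ is the propagator of $2\p_\eta-\Omega$, an orthogonal matrix. Duhamel's formula gives $|\p_\xi^iU|\lesssim r^{-i}$ for $i\le j$, uniformly in $\eta'\ge\eta$, where $r=(\eta-\xi)/2$. Differentiating under the integral, we obtain $|\p_\xi^j(r^{1/2}b)|\lesssim Nr^{-1/2-j}$. The bound for $\p_+^ja$ follows by time reversal.

\textbf{Step 2.} (Linearization with a cubic error.) Let $D$ be the connection on $v^*T\cN\otimes\mathbb C$, and put $\psi_0:=v_t$, $\psi_1:=v_r+iz$. For $\Psi=e^{\theta A}v$ we have
\[
\p_t\Psi=e^{\theta A}\psi_0,\qquad(\p_{x_1}+i\p_{x_2})\Psi=e^{i\theta}e^{\theta A}\psi_1 .
\]
These derivatives satisfy the Jacobi equation, whose curvature term is cubic in $\nabla v$. Thus, for $\ell=0,1$,
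\[
\big(D_t^2-D_r^2-r^{-1}D_r-r^{-2}(J+i\ell)^2\big)\psi_\ell\in\cO(N^3r^{-3}).
\]
Take an orthonormal frame which is parallel along $t=0$ and along each line $r=\mathrm{const}$. In this frame $D_t=\p_t$. The matrix $D_r-\p_r$ is the integral from $0$ to $t$ of the curvature evaluated on $(v_t,v_r)$. Since $|t|<r$, induction on the number of derivatives shows that it belongs to $\cO(N^2r^{-1})$, and that the preceding bounds hold in the frame. As $|Z(v)|\le N$, Section~\ref{ssec:basic} gives
\[
DP_k(v)\in\cO(N^2r^{-1}),\qquad(J-ik)P_k(v)\in\cO(N^2).
\]
Hence each of the finitely many nonzero functions $\varphi=P_k\psi_\ell$ satisfies, in the frame,
\begin{equation}\label{eq:lin}
(\p_t^2-L)\varphi\in\cO(N^3r^{-3}),\qquad L:=\p_r^2+r^{-1}\p_r-(k+\ell)^2r^{-2}.
\end{equation}

Apply \eqref{eq:sideways} to $w=\p_t^{2m}\varphi$, with $I_r=(1-r,r-1)$, and let $r'\to\infty$. The first term on the right is $O(r'^{\,\nu-1-2m})$ and disappears. In the integral we use $N(\rho)^3\le(\rho/r)^{3/4}N(r)^3$. Together with \eqref{eq:lin}, this yields
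\begin{equation}\label{eq:high}
|\p_t^{2m}\varphi|+|L^m\varphi|\lesssim N^3r^{-1-2m}\quad\text{in }\cD .
\end{equation}

\textbf{Step 3.} (Control by the data.) Let $s=\log r$, and regard $N$ as a function of $s>0$. Put $y(s):=r\varphi(0,r)$, and let $\vec y$ be the collection of these functions for all $k,\ell$. Then $|\vec y|=r|\nabla v(0,r)|$, so $\int_0^\infty|\vec y|^2\ud s\le2\eps^2$.

The identities
\[
D_tv_t=D_rv_r+\frac{v_r+Jz}r,\qquad D_tv_r=D_rv_t,\qquad D_tz=\frac{Jv_t}r
\]
express time derivatives through radial ones. They give $r^{j+1}|\p_t^j\varphi(0,r)|\lesssim\sum_{i\le j}|\vec y^{\,(i)}(s)|$. By Taylor's formula in $t$, \eqref{eq:high} and interpolation, for any $\delta>0$,
\[
\sup_{|t|<r-1}r|\nabla v|\lesssim\sum_{i<2m}|\vec y^{\,(i)}(s)|+N^3\lesssim\delta\|\vec y^{\,(2m)}\|_{L^\infty(s,s+1)}+C_\delta\|\vec y\|_{L^2(s,s+1)}+N^3 .
\]
By Step 1, the first and last terms on the right are $O((\delta+\eps^2)N(s))$. We take the weighted supremum defining $N$ and absorb them. This gives
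\[
N(s)^2\lesssim\int_s^\infty e^{-(s'-s)/2}|\vec y(s')|^2\ud s' .
\]
Therefore $\int_0^\infty N^2\ud s\lesssim\eps^2$, $|\vec y(s)|\le N(s)\to0$, and $N(s)\lesssim Y(s):=\sup_{s'\ge s}|\vec y(s')|$.

\textbf{Step 4.} (An ordinary differential equation.) At $t=0$, \eqref{eq:high} says that
\[
\prod_{j=0}^{m-1}\big((\p_s-1-2j)^2-(k+\ell)^2\big)y=f,\qquad|f|\lesssim N^3 .
\]
The characteristic roots $1+2j\pm(k+\ell)$ are integers, and zero occurs at most once. So there is a fundamental solution which is $O(e^{-9s/10})$ for $s>0$ and bounded for $s<0$. Its convolution with $\mathbf 1_{s>0}f\in L^1$ tends to zero as $s\to\infty$. The difference between $y$ and this convolution solves the homogeneous equation and tends to zero, so it is $O(e^{-9s/10})$. Hence
\[
|\vec y(s)|\le C_ve^{-9s/10}+C\int_0^se^{-9(s-s')/10}N^3\ud s'+C\int_s^\infty N^3\ud s' .
\]
By Step 3, $N^3\lesssim\eps^2Y$ and $\int_s^\infty N^3\ud s'\lesssim\eps^2Y(s)$. Taking the supremum over $[s,\infty)$ and absorbing, we get
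\[
Y(s)\le C_ve^{-9s/10}+C\eps^2\int_0^se^{-9(s-s')/10}Y(s')\ud s' .
\]
For small $\eps$, Gronwall's lemma gives $N(s)\lesssim Y(s)\le C_ve^{-3s/4}$.
\end{proof}

\subsection{Rigidity}

\begin{lem}\label{lem:rigid}
Let $v$ be non-radiative. Let $u_n$ be finite energy solutions with $E(u_n)\le E_0$, on intervals exhausting $\R$. Suppose that $\nabla u_n\to\nabla v$ in $C_{\rm loc}(\R;L^2_{\rm loc})$. Suppose also that $F_n\to F$ on each outgoing ray and $G_n\to G$ on each incoming ray, in $L^2_{\rm loc}$. Then $v_t=0$.
\end{lem}

\begin{proof}
Fix $\tau>2R_0$, and put $\sigma:=t+\tau$, $\rho:=(\sigma^2-r^2)^{1/2}$. Multiplying the two laws \eqref{eq:laws} by $\sigma/\rho$ and $1/\rho$ and adding them gives
\[
\p_t\frac{r(\sigma e+rp)}\rho-\p_r\frac{r(\sigma p+rq)}\rho=-\frac{r|\sigma u_t+ru_r|^2}{\rho^3}.
\]
We integrate this identity for $u_n$ over $0<t<T$, $0<r<t+\tau/2$. Set
\[
\cM_n^+(t):=\int_0^{t+\tau/2}\frac{\sigma e_n+rp_n}\rho\,r\ud r,\qquad \mathcal I_n^+:=\int_0^T\!\!\int_0^{t+\tau/2}\frac{|\sigma\p_tu_n+r\p_ru_n|^2}{\rho^3}\,r\ud r\ud t .
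\]
On the lateral boundary $\sigma-r=\tau/2$ and $\sigma+r\le3r$. The boundary integrand is
\[
\frac r{2\rho}\big((\sigma+r)|a_n|^2+(\sigma-r)|z_n|^2\big)\lesssim(r/\tau)^{1/2}F_n^2 .
\]
By Lemma~\ref{lem:decay}, $F^2\le C_vr^{-5/2}$ there. Hence, with $C_v$ independent of $T$ and $\tau$,
\begin{equation}\label{eq:mor}
\cM_n^+(T)+\mathcal I_n^+\le\cM_n^+(0)+C_v\tau^{-3/2}+o_n(1).
\end{equation}
Since $|p|\le e$, we have $(\sigma e+rp)/\rho\ge(1-r/\sigma)e\ge0$. The energy inside an outgoing ray is non-decreasing. So, for $0<\alpha<1$,
\begin{align*}
\cM_n^+(T)&\ge E(u_n(T);0,\alpha T)-\alpha E_0\\
&\ge E(u_n(0);0,\tau/2)-E(v(T);\alpha T,T+\tau/2)-\alpha E_0-o_n(1).
\end{align*}

Define $\cM_n^-$ and $\mathcal I_n^-$ in the same way from $u_n(-t,r)$. At $t=0$ the terms containing $p_n$ cancel, so
\[
\cM_n^+(0)+\cM_n^-(0)\le2E(u_n(0);0,\tau/2)+\frac C{\tau^2}\int_0^{\tau/2}r^2e_n(0,r)\,r\ud r .
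\]
Splitting the integral at $R_0$ and using Lemma~\ref{lem:decay}, we bound the last term by $C_v\tau^{-3/2}+o_n(1)$. Adding \eqref{eq:mor} to its time reversal, we find
\[
\limsup_{n\to\infty}(\mathcal I_n^++\mathcal I_n^-)\le C_v\tau^{-3/2}+2\alpha E_0+\sum_\pm E(v(\pm T);\alpha T,T+\tau/2).
\]
Now let $T\to\infty$, using \eqref{eq:v-selfsim}, and then $\alpha\to0$. We obtain
\[
\iint_{r<|t|+\tau/2}\frac{\big|(|t|+\tau)v_t+\operatorname{sgn}(t)\,rv_r\big|^2}{((|t|+\tau)^2-r^2)^{3/2}}\,r\ud r\ud t\le C_v\tau^{-3/2}.
\]
Multiply by $\tau$ and let $\tau\to\infty$. By Fatou's lemma, $\iint|v_t|^2\,r\ud r\ud t=0$.
\end{proof}

\subsection{Proof of the compactness lemma}
For the maps \eqref{eq:un} and $0<\eps<1$, define the concentration set
\[
\cC_n:=\{(t,r):E(u_n(t);r,3r)\ge\eps^2\}.
\]

\begin{lem}\label{lem:pointwise}
There are $T_n\to\infty$ and non-negative functions $f_n,g_n$ tending to zero in $L^2(\R)$ such that, for $|t|\le T_n$ and $r\le T_n$,
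\begin{equation}\label{eq:pointwise}
F_n\le f_n(t+r)+C_0r^{-1/2},\qquad G_n\le g_n(t-r)+C_0r^{-1/2},
\end{equation}
on almost every incoming, respectively outgoing, ray. The constant $C_0$ does not depend on $n$ or $\eps$. It can be replaced by $C_0\eps$ at each point $(t,r)$ for which $[t-r/\eps^2,t+r/\eps^2]\times[r,r/\eps^2]$ does not meet $\cC_n$.
\end{lem}

\begin{proof}
Take $T_n:=t_n/(8\lam_n)$. In the original variables, an outgoing ray from this region reaches the time $3t_n/2$ at a radius in $[3t_n/8,3t_n/4]$. Let $g_n$ be the value of $G_n$ on this segment, as a function of $\xi$, extended by zero. By \eqref{eq:selfsim}, $\|g_n\|_{L^2(\R)}\to0$.

Cut the integral in \eqref{eq:ray} into pieces on which the radius lies in $[\rho,2\rho]$, with $\rho=2^jr$. By \eqref{eq:flux}, each piece contributes at most
\[
C\rho^{-1/2}E(u_n(t+\rho-r);\rho,3\rho)^{1/2}.
\]
The sum is $O(r^{-1/2})$. Under the additional hypothesis, the terms with $\rho\le r/\eps^2$ gain a factor $\eps$, and the others sum to $O(\eps r^{-1/2})$. For $F_n$, follow the incoming rays back to the time $3t_n/4$, where their radius lies in $[t_n/8,t_n/2]$.
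\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compact}]
By the energy bound and the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly, and weakly in $H^1_{\rm loc}$, to a map $v$ of bounded energy. By \eqref{eq:pointwise}, $r|\nabla v|$ is bounded.

On compact sets, $|a_n|\lesssim1+f_n(\eta)$ and $|b_n|\lesssim1+g_n(\xi)$. So $\p_+b_n=\p_-a_n$ is bounded in $L^2_{\rm loc}$, by \eqref{eq:null}. The div-curl lemma \cite{Mu} then gives $a_n\otimes b_n\to a\otimes b$ in distributions. Hence $v$ solves \eqref{eq:wm}, and it is non-radiative.

Let $\mu$ be a weak limit of $r|b_n|^2-r|b|^2$. Comparing \eqref{eq:squares} for $u_n$ and for $v$ shows that $\p_+\mu=0$. By \eqref{eq:pointwise}, $0\le\mu\lesssim1/r$. So $\mu=0$, and $b_n\to b$ strongly in $L^2_{\rm loc}$ of space-time. As $\p_+b_n$ is bounded in $L^2_{\rm loc}$, the functions $b_n$ are equicontinuous along the outgoing direction, with values in $L^2_{\rm loc}(\mathrm d\xi)$. Thus the convergence holds on time slices, locally uniformly in $t$, and on every incoming ray. The same argument applies to $a_n$. Lemma~\ref{lem:rigid} now shows that $v$ is stationary.
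\end{proof}

\section{Decomposition of the solution and necks}

\subsection{Bubbles, necks and levels}

\begin{defn}
Let $t_n\to T_*$ and $0<r_n\ll t_n$. We call $(t_n,r_n)$ a \emph{neck sequence} if $E(u(t_n);r_n/R,Rr_n)\to0$ for every $R>1$. Its \emph{level} is $\lim_nE(u(t_n);0,r_n)$, when this limit exists. We denote by $\cL$ the set of all levels of neck sequences.
\end{defn}

For a neck sequence, every limit in Lemma~\ref{lem:compact} is constant. Together with the energy law, this gives the following property:
\begin{equation}\label{eq:persist}
\begin{gathered}
\text{if }|t_n'-t_n|\lesssim r_n,\text{ then }(t_n',r_n)\text{ is a neck sequence, and}\\
E(u(t_n');0,r_n)-E(u(t_n);0,r_n)\to0 .
\end{gathered}
\end{equation}

\begin{lem}\label{lem:weak}
Let $t_n\to T_*$. Along a subsequence, there are bubbles $\omega^1,\dots,\omega^M$, scales $\lam_{n,1}\ll\dots\ll\lam_{n,M}\ll t_n$, and numbers
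\[
0\le E_1^-<E_1^+\le E_2^-<\dots<E_M^+\le E_*,\qquad E_j^+-E_j^-=E(\omega^j),
\]
with the following properties.
\begin{enumerate}
\item At the scale $\lam_{n,j}$ the limit in Lemma~\ref{lem:compact} is $\omega^j$, and $E(u(t_n);0,r\lam_{n,j})\to E_j^-+E(\omega^j;0,r)$ for all $r>0$.
\item If $r_n\ll t_n$ and $|\log(r_n/\lam_{n,j})|\to\infty$ for all $j$, then $(t_n,r_n)$ is a neck sequence.
\item The open set $(0,E_*)\setminus\bigcup_j[E_j^-,E_j^+]$ is contained in $\cL$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with no scales. Whenever (2) fails, Lemma~\ref{lem:compact} provides a new bubble along a subsequence. Each bubble has energy at least $\eps_1$, so the process stops. A further extraction orders the scales and gives (1).

For $c$ in the set in (3), choose $r_n$ with $E(u(t_n);0,r_n)=c$. Then $r_n\ll t_n$ by Proposition~\ref{prop:rad}. By (1), no subsequence of $r_n$ is comparable to one of the $\lam_{n,j}$. So (2) applies.
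\end{proof}

In view of Lemma~\ref{lem:sard}, our goal is to prove that $\cL\subset\Sigma$. The next two subsections provide the tools.

\subsection{Slow motion at the inner end of a neck}
We measure the speed of a solution by the scale-invariant quantity
\[
\kappa(t_0,r):=\Big(\frac1r\int_{|t-t_0|\le r}|ru_t(t,r)|^2\ud t\Big)^{1/2}.
\]

\begin{lem}\label{lem:slow}
There are $\eps,\theta\in(0,1)$ and $C$ such that the following holds for large $n$. Let $u_n,f_n,g_n$ satisfy the conclusions of Lemma~\ref{lem:pointwise}. Let $|t_0|\le1$, $R\ge1$ and $0<\rho\le R^{-2}$. Suppose that $[t_0-R^2\rho,t_0+R^2\rho]\times[\rho,R^2\rho]$ does not meet $\cC_n$, and that
\[
\int_{t_0-R^2\rho}^{t_0+R^2\rho}(f_n^2+g_n^2)\le R^{-4}.
\]
Then $u_n$ satisfies $\kappa(t_0,r)\le CR^{-\theta}$ for $R^{-\theta}\rho\le r\le\rho$.
\end{lem}

\begin{proof}
We drop the index $n$ and normalize $t_0=0$, $\rho=1$. By \eqref{eq:pointwise}, $\kappa\lesssim1$, so we may assume that $R$ is large in terms of all the constants chosen below.

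For $r\le R$ let $I_r:=[-R-2r,R+2r]$. Let $\|f\|_I$ be the supremum of the averages of $|f|$ over the subintervals of $I$ of length $1/R$. Put $\eps_r:=\eps$ for $r\ge1$ and $\eps_r:=1$ for $r<1$. Lemma~\ref{lem:pointwise} gives, for $t\in I_r$,
\begin{equation}\label{eq:good-bad}
r|\nabla u|\le2C_0\eps_r+\zeta,\qquad\zeta:=r^{1/2}\big(f(t+r)+g(t-r)\big).
\end{equation}
Since $\int_{I_r}\zeta^2\ud t\lesssim R^{-3}$, we have $\|\zeta\|_{I_r}+\|\zeta^2\|_{I_r}\lesssim1/R$.

The function $\Phi:=(u,ru_t,ru_r)$ solves \eqref{eq:system} with $B=A^2$ and $\mathfrak f=\Theta(u)(r\nabla u,r\nabla u)$. Here $\Theta$ is a smooth, compactly supported family of bilinear maps on $\R^{3d}$, parametrized by $\R^d$.

\textbf{Step 1.} (A modulus of smoothness in time.) For $1/R\le h\le R$ define the seminorm
\[
K_h(w;I):=\inf_{\tilde w}\big(\|w-\tilde w\|_I+h^m\|\tilde w^{(m)}\|_{L^\infty(I)}\big).
\]
It is non-decreasing in $h$ and $I$. We claim that
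\begin{equation}\label{eq:moser}
K_h(\mathfrak f(r);I_r)\lesssim\eps_rK_h(\Phi(r);I_r)+(1+h)/R .
\end{equation}

If $w$ is bounded, then $K_h(w;I)\le\|w\|_\infty$. Taylor's formula on intervals of length $h$ shows that an almost minimizing $\tilde w$ satisfies
\[
\|\tilde w\|_\infty\lesssim\|\tilde w\|_I+h^m\|\tilde w^{(m)}\|_\infty\lesssim\|w\|_\infty .
\]
On an interval of length at least $R$ we have the Landau--Kolmogorov inequality
\begin{equation}\label{eq:LK}
\|\tilde w^{(j)}\|_\infty\lesssim\|\tilde w\|_\infty^{1-j/m}\big(\|\tilde w^{(m)}\|_\infty+R^{-m}\|\tilde w\|_\infty\big)^{j/m},\qquad0\le j\le m .
\end{equation}
Using $\tilde w_1\tilde w_2$ and $\Theta(\tilde u)$ as competitors, the Leibniz and chain rules give, on $I_r$,
\begin{align*}
K_h(w_1w_2)&\lesssim\|w_1\|_\infty K_h(w_2)+\|w_2\|_\infty K_h(w_1)+\|w_1\|_\infty\|w_2\|_\infty h/R,\\
K_h(\Theta(u))&\lesssim K_h(u)+h/R .
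\end{align*}
Let $V$ be the nearest point to $r\nabla u$ in the ball of radius $2C_0\eps_r$. By \eqref{eq:good-bad}, $\|r\nabla u-V\|_{I_r}$ and $\|\mathfrak f-\Theta(u)(V,V)\|_{I_r}$ are $O(1/R)$. Applying the two estimates above to $\Theta(u)(V,V)$ proves \eqref{eq:moser}.

Next fix a smooth function supported in $(-1,1)$, with integral one and vanishing moments of orders $1,\dots,m$. Let $S_h$ be the associated mollification in $t$ at scale $h$. Let $T_h$ be convolution with the compactly supported kernel for which $\p_tT_h=1-S_h$. Both $T_h$ and $1-S_h$ annihilate polynomials of degree less than $m$. Treating $w-\tilde w$ and $\tilde w$ separately, we obtain
\begin{equation}\label{eq:mollify}
\|(1-S_h)w\|_{I'}+h^{-1}\|T_hw\|_{I'}+h^m\|\p_t^mS_hw\|_{L^\infty(I')}\lesssim K_h(w;I),
\end{equation}
where $I'$ is $I$ shortened by $h$ at both ends.

\textbf{Step 2.} (The linear flow contracts.) Let $\Lambda\ge4$ and $\delta\le\frac12$ be constants to be chosen, and put
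\[
Y(r):=K_{\delta r}(\Phi(r);I_r),\qquad(\delta R)^{-1}\le r\le R .
\]
By \eqref{eq:good-bad}, $Y\lesssim1$. Let $\cU(r,r')$ be the propagator of \eqref{eq:system} with $\mathfrak f=0$. We claim that, for suitable $\Lambda$ and $\delta$, and $\Lambda r\le R$,
\begin{equation}\label{eq:contract}
K_{\delta r}\big(\cU(r,\Lambda r)\Phi(\Lambda r);I_r\big)\le\tfrac14Y(\Lambda r).
\end{equation}
Put $h:=\delta\Lambda r$ and split $\Phi(\Lambda r)=S_h\Phi+(1-S_h)\Phi$. The solution on $I_r$ depends only on the data in $I_{\Lambda r}$ shortened by $h$, and all norms below are taken within this domain of dependence.

For the first part, \eqref{eq:sideways} and \eqref{eq:mollify} give
\[
(\delta r)^m\|\p_t^m\cU(r,\Lambda r)S_h\Phi\|_\infty\lesssim\Lambda^{\nu-m}Y(\Lambda r)=\Lambda^{-1}Y(\Lambda r).
\]
For the second part, note that the relation $\Phi_1=r\p_t\Phi_0$ is preserved by convolution in $t$ and by $\cU$. So, for $r\le r'\le\Lambda r$, we can write $\cU(r',\Lambda r)(1-S_h)\Phi=(w,r'w_t,r'w_r)$. This equals $\p_t\,\cU(r',\Lambda r)T_h\Phi$. Hence $r'w$ is the middle component of $\cU(r',\Lambda r)T_h\Phi$, and
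\[
\|w(r')\|\le C_\Lambda\delta\,Y(\Lambda r).
\]
We now integrate $(\p_t^2-\p_r^2)(r^{1/2}w)=r^{-3/2}(A^2+\frac14)w$ along rays, from $\Lambda r$ to $r$. At the radius $\Lambda r$, the first derivatives of $r^{1/2}w$ have norm $O((\Lambda r)^{-1/2}Y(\Lambda r))$. We find
\[
\|\cU(r,\Lambda r)(1-S_h)\Phi\|_{I_r}\le\big(C\Lambda^{-1/2}+C_\Lambda\delta\big)Y(\Lambda r).
\]
Choosing $\Lambda$ large, and then $\delta$ small, proves \eqref{eq:contract}. From now on constants may depend on $\Lambda$ and $\delta$.

\textbf{Step 3.} (Iteration.) By \eqref{eq:sideways}, the linear propagator between two radii in $[r,\Lambda r]$ is bounded for the seminorms $K_h$, with $h=\delta\Lambda r$ fixed. Duhamel's formula, \eqref{eq:moser} and Gronwall's lemma give
\[
K_h(\Phi(r');I_{r'})\lesssim Y(\Lambda r)+(1+r)/R\qquad(r\le r'\le\Lambda r).
\]
Using Duhamel's formula again, now with \eqref{eq:contract}, we get
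\[
Y(r)\le\big(\tfrac14+C\eps_r\big)Y(\Lambda r)+C(1+r)/R .
\]
Fix $\eps$ with $C\eps\le\frac14$. Iterating from $r\simeq R$ gives $Y(r)\lesssim R^{-\theta_0}$ for $1\le r\le\Lambda$, where $\theta_0:=\log2/\log\Lambda$. Below $r=1$, each step loses at most a fixed factor. So $Y(r)\lesssim r^{-C}R^{-\theta_0}\le R^{-\theta_0/2}$ for $R^{-\theta}\le r\le1$, if $\theta$ is small.

For such $r$, put $h:=\delta r$ and write $ru_t=(1-S_h)(ru_t)+r\p_tS_hu$. By \eqref{eq:mollify}, and by \eqref{eq:LK} with $j=1$,
\[
\|ru_t\|_{[-R,R]}\lesssim Y(r)+Y(r)^{1/m}+1/R\lesssim R^{-\theta_0/(2m)} .
\]
Finally, \eqref{eq:good-bad} implies $|ru_t|^2\lesssim|ru_t|+\zeta^2$. Hence $\kappa(0,r)^2\lesssim R^{-\theta_0/(2m)}$, and the lemma follows after decreasing $\theta$.
\end{proof}

We keep this value of $\eps$ in the definition of $\cC_n$ from now on.

\subsection{The energy of a slow neck}
The next lemma says that slow motion makes the tension $r^2q$ essentially constant in $r$, and that the tension accounts for all the energy of a neck.

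\begin{lem}\label{lem:tension}
Let $(t_n,\sigma_n)$ be a neck sequence and $0<\alpha_n\ll\sigma_n$. Suppose that, for some $C,\vartheta>0$,
\[
\kappa(t_n,r)\le C(r/\sigma_n)^\vartheta\qquad(\alpha_n\le r\le\sigma_n).
\]
Then there are numbers $h_n$ such that, uniformly for $\alpha_n\le r_1<r_2\le\sigma_n$,
\begin{equation}\label{eq:tension}
\int_{r_1}^{r_2}q(t_n,r)\,r\ud r=h_n\log\frac{r_2}{r_1}+o(1).
\end{equation}
Suppose moreover that $\beta_n\in[\alpha_n,\sigma_n]$, and that $(t_n,r_n)$ is a neck sequence whenever $r_n\in[\beta_n,\sigma_n]$. Then
\begin{equation}\label{eq:neck-energy}
E(u(t_n);\beta_n,\sigma_n)=h_n\log\frac{\sigma_n}{\beta_n}+o(1).
\end{equation}
\end{lem}

\begin{proof}
Normalize $t_n=0$ and $\sigma_n=1$. Since $q=0$ for stationary solutions, Lemma~\ref{lem:compact} gives, for each $R>1$,
\begin{equation}\label{eq:q-local}
\sup_{0<\rho\le1}\int_{\rho/R}^{R\rho}|q(0,r)|\,r\ud r\to0 .
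\end{equation}
For $s\in[\log\alpha_n+1,-1]$, consider the box $|t|\le e^{s-2}$, $|\log r-s|\le1$. Let $k_n(s)$ be the norm of $ru_t$ in $L^2$ of this box, for the measure $e^{-s}\ud t\ud r/r$. By hypothesis $k_n(s)\lesssim e^{\vartheta s}$, and by Lemma~\ref{lem:compact} $k_n(s)\to0$ for each fixed $s$. By dominated convergence,
\begin{equation}\label{eq:k}
\int_{\log\alpha_n+1}^{-1}|s|\,k_n(s)\ud s\to0 .
\end{equation}

Fix $0\le\chi\in C_c^\infty(-1,1)$ with integral one, and write
\[
\langle w\rangle(t,s):=\int\chi(\log r-s)\,w(t,r)\frac{\ud r}r,\qquad W:=|Au|^2 .
\]
By the energy law, the bound $|\p_tW|\lesssim|u_t|$ and the Cauchy--Schwarz inequality, $\langle r^2e\rangle$ and $\langle W\rangle$ vary by $O(k_n(s))$ for $|t|\le e^{s-2}$. The same holds for $\langle r^2q\rangle=\langle r^2e\rangle-\langle W\rangle$, and for the derivatives of these quantities in $s$. So each of them agrees at $t=0$ with its smooth time average over the box, up to $O(k_n(s))$.

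The second law in \eqref{eq:laws} reads $r\p_r(r^2q)=r\p_t(r^2p)+|ru_t|^2$. Averaging it over the box and integrating by parts in $t$, we see that $H_n(s):=\langle r^2q\rangle(0,s)$ satisfies $|H_n'|\lesssim k_n$. Put $h_n:=H_n(\log\alpha_n+1)$. By \eqref{eq:k},
\[
\int_{\log\alpha_n+1}^{-1}|H_n(s)-h_n|\ud s\to0 .
\]
By \eqref{eq:q-local}, $h_n\to0$ and the errors at the endpoints $r_1,r_2$ are $o(1)$. This proves \eqref{eq:tension}.

Since the eigenvalues of $A$ lie in $i\Z$, we have $|A^2u|^2\ge W$. Equation \eqref{eq:wm} therefore gives
\[
\tfrac12\big((r\p_r)^2-r^2\p_t^2\big)W\ge W-C|ru_t|^2-CW^{1/2}r^2e .
\]
Put $e_n(s):=E(u(0);e^{s-2},e^{s+2})$. By finite speed of propagation, this bounds the energy on each time slice of the box. By the one-dimensional Sobolev inequality, $W\lesssim e_n(s)$ there. Averaging as before, we obtain at $t=0$
\[
\langle W\rangle\le\tfrac12\p_s^2\langle W\rangle+Ck_n(s)+Ce_n(s)^{3/2}.
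\]
Integrate over $\log\beta_n+1\le s\le-1$. On this interval $\sup e_n\to0$, while $\int e_n\ud s\lesssim1$ and $|\p_s\langle W\rangle|\lesssim e_n$. Hence $\int_{\beta_n}^1|z|^2\,r\ud r\to0$. As $e=q+|z|^2$, \eqref{eq:neck-energy} follows from \eqref{eq:tension}.
\end{proof}

\section{Conclusion of the proof}

\subsection{Quantization of the levels}

\begin{prop}\label{prop:levels}
We have $\cL\subset\Sigma$.
\end{prop}

\begin{proof}
Suppose not, and choose $c\in\cL\setminus\Sigma$ with $c<\inf(\cL\setminus\Sigma)+\eps_1$. Then
\begin{equation}\label{eq:induction}
\cL\cap[0,c-\eps_1]\subset\Sigma .
\end{equation}
Since $\Sigma$ is closed, there is $\delta>0$ with $[c-2\delta,c]\cap\Sigma=\emptyset$. As $0\in\Sigma$, we have $c>2\delta$. Fix a number $D\ge3$ with $D\delta/2>E(u)$.

Take a neck sequence of level $c$, and let $u_n$ be the corresponding maps \eqref{eq:un}. We work in the rescaled variables, and call a sequence of points a neck sequence if it is one in the original variables. By \eqref{eq:persist}, $(s_n,1)$ is a neck sequence of level $c$ for every bounded sequence $s_n$. We pass to subsequences freely.

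\textbf{Step 1.} (All the neck energy is in the outermost neck.) Let $s_n$ be bounded. We claim that, along a subsequence, there are $\beta_n\to0$ such that
\begin{equation}\label{eq:star}
\begin{gathered}
\int_0^{\beta_n}|q_n(s_n,r)|\,r\ud r\to0,\qquad\lim_nE(u_n(s_n);0,\beta_n)<c-2\delta,\\
(s_n,r_n)\text{ is a neck sequence whenever }r_n\in[\beta_n,1].
\end{gathered}
\end{equation}
Apply Lemma~\ref{lem:weak} at these times. In the rescaled variables, we may assume that each scale tends to $0$ or to $\infty$. If none tends to $0$, take $\beta_n$ so small that $E(u_n(s_n);0,\beta_n)\to0$.

Otherwise let $\lam_{n,j}$ be the largest scale tending to $0$. Then $E_j^+\le c$, so $E_j^-\le c-\eps_1$. By Lemma~\ref{lem:weak}(3), \eqref{eq:induction} and Lemma~\ref{lem:sard}, the intervals $[E_i^-,E_i^+]$ with $i\le j$ cover $[0,E_j^+]$. Hence $E_j^+=\sum_{i\le j}E(\omega^i)\in\Sigma$, and so $E_j^+<c-2\delta$. Take $\beta_n:=R_n\lam_{n,j}$, with $R_n\to\infty$ so slowly that $\beta_n\to0$ and $E(u_n(s_n);0,\beta_n)\to E_j^+$. The bubbles exhaust the energy in $(0,\beta_n)$, and $q=0$ for each of them. This proves \eqref{eq:star}.

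\textbf{Step 2.} (Choice of a good time.) Recall that $f_n^2+g_n^2\to0$ in $L^1(\R)$. By the weak type bound for the maximal function, for large $n$ there is a time in $[-1,1]$ at which the maximal function of $f_n^2+g_n^2$ is at most one. We translate $u_n$, $f_n$ and $g_n$ so that this time is $0$. The conclusions of Lemma~\ref{lem:pointwise} are preserved, and
\begin{equation}\label{eq:maximal}
\int_{-\rho}^\rho(f_n^2+g_n^2)\le2\rho\qquad\text{for all }\rho>0 .
\end{equation}
Choose $\mu_n$ with $E(u_n(0);0,\mu_n)=c-\delta$. Then $\mu_n\to0$. By \eqref{eq:star} with $s_n=0$,
\begin{equation}\label{eq:outer}
(0,r_n)\text{ is a neck sequence whenever }r_n\in[\mu_n,1].
\end{equation}

\textbf{Step 3.} (The bubbles stay deep inside the neck.) We claim that, for large $n$,
\begin{equation}\label{eq:deep}
r<(\mu_n+|t|)^D\qquad\text{for all }(t,r)\in\cC_n\text{ with }|t|\le1,\ r\le1 .
\end{equation}
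If not, let $(s_n,\lam_n)$ maximize $r/(\mu_n+|t|)^D$ on this set. The maximum is at least one, and it is attained because $\cC_n$ is closed in $\{r>0\}$. Put $\sigma_n:=\mu_n+|s_n|$ and $\tilde\lam_n:=2^{D+1}\lam_n$, and let $\beta_n$ be given by \eqref{eq:star} at the times $s_n$.

No subsequence of $(s_n,\lam_n)$ is a neck sequence, so $\lam_n\ll\beta_n$. As $\sigma_n^D\le\lam_n$, we get $\sigma_n\to0$. By \eqref{eq:outer} and \eqref{eq:persist}, $(s_n,\sigma_n)$ is a neck sequence, and $E(u_n(s_n);0,\sigma_n)\ge c-\delta-o(1)$. Therefore
\begin{equation}\label{eq:order}
\tilde\lam_n\ll\beta_n\ll\sigma_n,\qquad E(u_n(s_n);\beta_n,\sigma_n)\ge\delta-o(1).
\end{equation}
By maximality, $\cC_n$ has no point with $|t-s_n|\le\sigma_n$ and $\tilde\lam_n\le r\le\sigma_n$.

For $\rho\in[\tilde\lam_n,\sigma_n]$ we apply Lemma~\ref{lem:slow} with $t_0=s_n$ and $R=(\sigma_n/\rho)^{1/(8D)}$. Its first hypothesis holds because $R^2\rho\le\sigma_n$. Since $\rho\ge\sigma_n^D$, we have $R^{-4}\ge\sigma_n^{1/2}\ge4\sigma_n$, so the second follows from \eqref{eq:maximal}. Put
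\[
\theta_1:=\frac\theta{8D},\qquad\alpha_n:=\tilde\lam_n\big(\tilde\lam_n/\sigma_n\big)^{\theta_1}.
\]
Taking $\rho=\max(r,\tilde\lam_n)$, we obtain $\kappa(s_n,r)\lesssim(r/\sigma_n)^{\theta_1/2}$ for all $r\in[\alpha_n,\sigma_n]$. So Lemma~\ref{lem:tension} applies.

By \eqref{eq:neck-energy} and \eqref{eq:order}, $h_n\log(\sigma_n/\beta_n)\ge\delta-o(1)$. In particular $h_n>0$, and \eqref{eq:tension} gives
\[
\int_{\alpha_n}^{\tilde\lam_n}q_n(s_n,r)\,r\ud r=\theta_1h_n\log\frac{\sigma_n}{\tilde\lam_n}+o(1)\ge\theta_1\delta-o(1).
\]
This contradicts the first statement in \eqref{eq:star}, and proves \eqref{eq:deep}.

\textbf{Step 4.} (A deep neck has too much energy.) Let $\mu_n^{D/2}\le\rho\le4^{-D}$, and apply Lemma~\ref{lem:slow} with $t_0=0$ and $R=\rho^{-1/8}$, so that $R^2\rho=\rho^{3/4}$. By \eqref{eq:deep}, the points of $\cC_n$ with $|t|\le\rho^{3/4}$ and $r\le1$ satisfy
\[
r<\big(\rho^{2/D}+\rho^{3/4}\big)^D\le2^D\rho^2\le\rho .
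\]
Also $2\rho^{3/4}\le\rho^{1/2}=R^{-4}$, so \eqref{eq:maximal} gives the second hypothesis. For $\rho\ge4^{-D}$ we simply use $\kappa\lesssim1$. Thus
\[
\kappa(0,r)\lesssim_Dr^{\theta/8}\qquad(\mu_n^{D/2}\le r\le1).
\]
In view of \eqref{eq:outer}, Lemma~\ref{lem:tension} applies with $\sigma_n=1$, $\alpha_n=\mu_n^{D/2}$ and $\beta_n=\mu_n$. By \eqref{eq:neck-energy}, $h_n\log(1/\mu_n)\to\delta$. Since $q\le e$, \eqref{eq:tension} yields
\[
E(u)\ge\int_{\alpha_n}^1q_n(0,r)\,r\ud r=\frac D2\,\delta+o(1).
\]
This contradicts the choice of $D$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t_n\to T_*$ and apply Lemma~\ref{lem:weak}. By Proposition~\ref{prop:levels}, the open set in part (3) is contained in $\Sigma$, so it is empty by Lemma~\ref{lem:sard}. Hence $\sum_jE(\omega^j)=E_*$.

On each annulus $\lam_{n,j}/R<r<R\lam_{n,j}$, the difference $\nabla u(t_n)-\nabla\omega^j_{\lam_{n,j}}$ tends to zero in $L^2$. The energy of $u(t_n)$ in the rest of $(0,t_n/2)$ converges to $E_*-\sum_jE(\omega^j;1/R,R)$. This tends to zero as $R\to\infty$, and so does the energy of each bubble outside its annulus. Thus
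\[
\Big\|\mathbf 1_{r<t_n/2}\nabla u(t_n)-\sum_{j=1}^M\nabla\omega^j_{\lam_{n,j}}\Big\|_{L^2}\to0 .
\]
Together with Proposition~\ref{prop:rad}, this is \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Harmonic maps $\bS^2\to\bS^2$ are holomorphic or antiholomorphic. In a stereographic coordinate, the non-constant equivariant ones are therefore $cr^{\pm k}e^{ik\theta}$ with $c\ne0$. So the bubbles are the maps $\mathcal R_\phi Q^\iota_\lam$. Each has energy $2k$, half of which lies in $r<\lam$. In particular $M=E_*/(2k)$ does not depend on the sequence in Theorem~\ref{thm:main}.

With time normalized so that $t\to T_*$, define $\lam_j(t)$ by
\[
E(u(t);0,\lam_j(t))+\lam_j(t)/t=(2j-1)k,\qquad1\le j\le M .
\]
The left side is continuous, and strictly increasing in $\lam_j$, so $\lam_j(t)$ is well defined and continuous. Consider any sequence along which \eqref{eq:main} holds, with the scales normalized so that $\omega^j=\mathcal R_{\phi^j}Q^{\iota^j}$. Then $\lam_j(t_n)/\lam_{n,j}\to1$, and $u(t_n,\lam_j(t_n)\,\cdot)\to\omega^j$ locally uniformly.

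It follows that $u(t,\lam_j(t))$ approaches the equator as $t\to T_*$. Let $\phi_j(t)$ be a continuous determination of its longitude. Similarly, the third component of $u(t,\lam_j(t)/2)$ is eventually bounded away from zero, so it has a constant sign $\iota_j$. Along each of the sequences above, $\iota^j=\iota_j$ and $e^{i\phi_j(t_n)}\to e^{i\phi^j}$. Since every sequence has such a subsequence, the stated convergence holds.

Between two consecutive bubbles the energy is small. So $|Au|$ is uniformly small there, and $u$ stays near one pole. Hence $\iota_{j+1}=-\iota_j$.
\end{proof}

\subsection{Absence of elastic collisions}

\begin{proof}[Proof of Proposition~\ref{prop:inelastic}]
If the forward radiation vanishes, then $E(u(t);t/2,\infty)\to0$, so $G_\infty=0$. By \eqref{eq:ray}, $G\lesssim r^{-1/2}$. In the same way, the vanishing of the backward radiation gives $F\lesssim r^{-1/2}$. Thus $u$ is non-radiative, and Lemma~\ref{lem:rigid} applies with $u_n=v=u$.
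\end{proof}

\end{document}
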